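\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tp}{\intercal}
\newcommand{\eps}{\varepsilon}

\title[Gaps between values of generic ternary forms]{The Davenport--Lewis conjecture for almost all ternary forms via decoupling}
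\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the gaps between the values at integer points of almost every positive definite ternary quadratic form tend to zero. For almost every indefinite ternary form, we approximate every large real number by a value at an integer vector of optimal size. The method also lowers the exponent $d/2$ of Jarn\'ik and Schmidt, for the lattice-point remainder of almost every ellipsoid in $\R^d$, to $(d-1)/2+1/(2d)$ when $d\ge3$ and to $3/5$ when $d=2$.
\end{abstract}
\maketitle

\section{Introduction}
Let $Q$ be a nondegenerate real quadratic form in $d\ge3$ variables which is irrational, that is, not a multiple of a rational form. If $Q$ is indefinite, its values on $\Z^d$ are dense, by Margulis's solution of the Oppenheim conjecture \cite{Ma}. The number of $x\in\Z^d$ with $|x|<T$ and $a<Q(x)<b$ was determined asymptotically by Eskin--Margulis--Mozes \cite{EMM98,EMM05} and by Kim \cite{Kim}, under a Diophantine hypothesis in signatures $(2,1)$ and $(2,2)$. Kim and Oh \cite{KO} recently found a second proof in signature $(2,2)$.

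In these theorems the window $(a,b)$ stays fixed. The values of $Q$ on a ball of radius $T$, however, spread over a range of length comparable to $T^2$, and one would like to know that every short window in this range receives its share. For a definite form this is the only version of the problem. Davenport and Lewis \cite{DL} conjectured that the gaps between consecutive values of an irrational positive definite form tend to zero when $d\ge5$. This was proved by Bentkus--G\"otze \cite{BG} for $d\ge9$ and by G\"otze \cite{Go04} for $d\ge5$; see also \cite{BGHM}. The statement is expected to hold as soon as $d\ge3$ (see \cite{Gor}), and we use the name Davenport--Lewis conjecture for this stronger form. It fails for $d=2$, since there are then only $O(R)$ values below $R$.

In this paper we prove the conjecture for almost every form in the smallest possible dimension, $d=3$. To our knowledge, not even the existence of a ternary form whose gaps tend to zero was known before. For a positive definite $Q$, put
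$$
N_Q(a,b):=\#\{x\in\Z^d:a<Q(x)<b\}.
$$
The words ``almost every'' refer to Lebesgue measure on the space of all quadratic forms in $d$ variables.

\subsection*{Main theorem}

\begin{theorem}\label{thm:main}
For almost every positive definite ternary form $Q$ and every $\eps>0$,
$$
N_Q(a,b)\sim\frac{4\pi}{3\sqrt{\det Q}}\,\bigl(b^{3/2}-a^{3/2}\bigr)\qquad(a\to\infty),
$$
uniformly for $b-a\ge a^{-1/14+\eps}$. In particular, the gaps between consecutive values of $Q$ tend to zero. Moreover, the positive definite ternary forms whose gaps do not tend to zero make up a set of Hausdorff dimension at most $6-\frac14$.
\end{theorem}

In spectral terms, the gaps in the Laplace spectrum of almost every flat $3$-torus tend to zero. This concerns every gap, and so does not follow from information on the pair correlation such as that in \cite{KMW}.

The asymptotic formula is a case of the next theorem. Call a form \emph{admissible} if it is positive definite, or if it is ternary and nondegenerate. Set
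$$
\gamma_d=\frac{d-3}2+\frac1{4d+2}.
$$

\begin{theorem}\label{thm:general}
Let $d\ge3$, and let $f\ge0$ be a nonzero smooth function on $S^{d-1}$. For almost every admissible form $Q$ which is positive on $\supp f$, and every $\eps>0$,
$$
\sum_{\substack{x\in\Z^d\\a<Q(x)<b}}f(x/|x|)\sim\int_{a<Q(x)<b}f(x/|x|)\,dx\qquad(a\to\infty),
$$
uniformly for $b-a\ge a^{-\gamma_d+\eps}$.
\end{theorem}

For $d=3$, this is an analogue for generic forms of Duke's equidistribution theorem \cite{Du}. The second-moment method of Schmidt \cite{Sch} gives the exponent $(d-4)/4$ in place of $\gamma_d$. No exponent larger than $(d-2)/2$ is possible, for lack of lattice points.

For indefinite forms we obtain a metric Oppenheim theorem whose dependence on the target is optimal.

\begin{cor}\label{cor:indefinite}
For almost every indefinite form $Q$ in $d\ge3$ variables there is $C>0$ with the following property. If $\eps>0$, $a\in\R$, and $|a|$ is large in terms of $Q$ and $\eps$, then some $x\in\Z^d$ satisfies
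$$
|x|\le C|a|^{1/2},\qquad |Q(x)-a|<|a|^{-1/14+\eps}.
$$
\end{cor}

Thus vectors of length $O(T)$ reach the targets of size $T^2$. For generic ternary forms, the results of Bourgain \cite{Bo}, Ghosh--Kelmer \cite{GK} and Kelmer--Yu \cite{KY} reach targets of size at most $T^{1-\eps}$.

\subsection*{Lattice points in ellipsoids}
For positive definite $Q$, let
$$
E_Q(T):=\#\{x\in\Z^d:Q(x)\le T^2\}-\vol\{x\in\R^d:Q(x)\le T^2\}.
$$
It is classical that $E_Q(T)$ is never $o(T^{(d-1)/2})$. G\"otze conjectured that $E_Q(T)\ll T^{(d-1)/2+\eps}$ for almost every $Q$; see \cite{Ke}, where this bound is proved in mean square over $Q$. For all radii at once, Jarn\'ik \cite{Ja} obtained the exponent $d/2$ for almost every diagonal form with $d\ge4$, and Schmidt \cite{Sch} obtained it for almost every form. For $d=2$ and $d=3$, the exponents $131/208$ of Huxley \cite{Hu} and $231/158$ of Guo \cite{Guo}, valid for every ellipsoid, are smaller. We know of no better bounds for generic forms.

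\begin{theorem}\label{thm:remainder}
Put $\vartheta_2=\frac35$ and $\vartheta_d=\frac{d-1}2+\frac1{2d}$ for $d\ge3$. For almost every positive definite form $Q$ in $d\ge2$ variables and every $\eps>0$,
$$
E_Q(T)\ll_{Q,\eps}T^{\vartheta_d+\eps}\qquad(T\ge1).
$$
\end{theorem}

All of these results are metric. They exhibit no particular form, and they leave open both the Davenport--Lewis conjecture for every irrational ternary form and the full conjecture of G\"otze.

The earlier metric arguments rest on a second moment. For Theorem~\ref{thm:main}, even a sharp fourth moment would fall short, and we prove a fifth-moment bound which is sharp up to $T^\eps$. We do so by combining Fourier decoupling in the coefficients of $Q$ with a geometry-of-numbers estimate for clusters of lattice points near a quadric.

\subsection*{Organization of the paper}
Section~2 fixes notation and describes the argument. Section~3 states the decoupling inequality in the form we need, and Section~4 collects mean-value estimates. Section~5 proves the cluster estimate, which is the main arithmetic step. Sections~6 and~7 give the moment bounds for thin and thick shells. The theorems are deduced in Section~8.

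\section{Notation and proof ideas}

\subsection*{Notation}
We identify quadratic forms with elements of the space $\Sym_d$ of real symmetric matrices, and write $Q(x,y)=x^\tp Qy$ and $e(s)=e^{2\pi is}$. Fourier transforms on $\Sym_d$ use the trace pairing, so that $Q\mapsto e(tQ(x))$ has frequency $txx^\tp$.

We fix a closed ball $\cK\subset\Sym_d$ whose concentric double $\cK^*$ consists of admissible forms. We also fix a closed cone $\Sigma\subset\R^d$, not necessarily convex, such that every form in $\cK^*$ is positive on $\Sigma\smallsetminus\{0\}$. Implied constants may depend on $d$, $\cK$, $\Sigma$ and the fixed smooth weights. The parameter $T$ is large, and $J_T=[T^2/2,9T^2]$. We write $A\lesssim B$ if $A\ll_\eps T^\eps B$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O_k(T^{-k})$ for every $k$.

Let $Q\in\cK^*$, $R\asymp T^2$ and $0<\Delta\le T$. Since $|x|^2=Q(x)/Q(x/|x|)$, any $x,x'\in\Sigma$ with $|Q(x)-R|\le\Delta$ and $|Q(x')-R|\le\Delta$ have length $\asymp T$ and satisfy
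\begin{equation}\label{eq:radial}
|x-x'|\ll T\left|\frac x{|x|}-\frac{x'}{|x'|}\right|+\frac\Delta T.
\end{equation}

For dyadic $\rho\le1$, divide each facet of $[-1,1]^d$ into cubes of side $\rho$. The cones over these cubes are called \emph{sectors}, and $\Theta_\rho$ is the set of them. We assign boundary points so that the sectors partition $\R^d\smallsetminus\{0\}$. The cone over the doubled cube is denoted by $2\theta$. Note that $\#\Theta_\rho\asymp\rho^{1-d}$.

A function $\psi$ on $\R$ is \emph{annular} if $\widehat\psi$ is smooth and supported in $\frac12\le|t|\le2$. Our estimates are uniform over families of annular functions for which each derivative of $\widehat\psi$ is uniformly bounded. To pass from one window to all windows, we use the Sobolev inequality
\begin{equation}\label{eq:sobolev}
\sup_{R\in J_T}|F(R)|^p\ll_p\frac1\Delta\int_{J_T}\bigl(|F(R)|^p+|\Delta F'(R)|^p\bigr)\,dR\qquad(0<\Delta\le T^2).
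\end{equation}

\subsection*{Proof ideas}
Take $d=3$. A window of length one near $T^2$ should contain about $V=T$ values, and there are about $T^2$ such windows. If the $p$th moment of the error has the Gaussian size $V^{p/2}$, then a given window is empty with probability $O(T^{-p/2})$. We therefore need $p>4$. Moment formulas on the space of unimodular lattices do not provide this, because there the $p$th moment of a lattice-point count is infinite for $p\ge d$.

We regard the count as a function of $Q$. Its frequencies $txx^\tp$ lie on the cone of matrices of rank one, and different directions of $x$ give different parts of this cone. Decoupling shows that the contributions of different sectors add up like independent random variables in $L^p$, for $p\le2d+2$. We cut the shell into $V$ caps of volume one. It then remains to prove that the number of lattice points in such a cap has $p$th moment $\lesssim1$.

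This is an upper bound, so no cancellation is needed, and we establish it for $p=2d-1$. The exponent comes from Castelnuovo's observation that $2j-1$ vectors in general position in $\R^j$ impose independent conditions on quadratic forms. From a cluster of lattice points we extract a large subset that is in quantitatively general position within its own span. We then count the resulting tuples by Siegel's formula. A cluster of rank $j<d$ imposes fewer conditions, but such clusters are rarer and smaller, and the two effects balance exactly at $p=2d-1$.

For thick shells, the caps to which we can decouple are flat, or else are treated by Poisson summation. In either case we are led to count lattice points in a cylinder with a random axis. This is controlled by the moments of the height function $\alpha$ of \cite{EMM98}.

\begin{remark}
The linear dependence of $Q(x)$ on $Q$ also underlies the work of Sarnak \cite{Sa} and VanderKam \cite{VK} on generic flat tori. Applying decoupling for cones to incidences with thin annuli goes back to Wolff \cite{Wo}. The reduction to sets in general position is a discrete version of the broad--narrow argument of Bourgain--Guth \cite{BGu}, and the sorting of tuples by their rational relations follows Rogers \cite{Ro}.
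\end{remark}

\section{Decoupling in the space of quadratic forms}

Our starting point is the decoupling theorem for quadratic Parsell--Vinogradov systems. It is due to Bourgain--Demeter \cite{BD1,BD2} for $n\le2$ and to Guo--Zhang \cite{GZ} in general; see \cite{GZK} for the formulation with Fourier supports. For a cube $\tau$, let $A\tau$ be its concentric dilate by $A$.

\begin{theorem}\label{thm:PV}
Let $n\ge1$, $2\le p\le2n+4$, $A\ge1$ and $\eps>0$. Let $\tau$ range over the dyadic cubes of side $\nu$ in $[0,1]^n$, and let $F_\tau$ be Schwartz functions on $\R^n\times\Sym_n$ with
$$
\supp\widehat{F_\tau}\subset\{(u,M):u\in A\tau,\ \|M-uu^\tp\|\le A\nu^2\}.
$$
Then
$$
\Bigl\|\sum_\tau F_\tau\Bigr\|_p\ll_{n,p,A,\eps}\nu^{-n(\frac12-\frac1p)-\eps}\Bigl(\sum_\tau\|F_\tau\|_p^p\Bigr)^{1/p}.
$$
\end{theorem}

We pass to the cone by the iteration of Pramanik--Seeger \cite{PS}, as in \cite{BD1}. Put $n=d-1$. For a cube $\tau\subset[0,1]^n$ of side $\nu$, let $\Gamma_A(\tau)\subset\Sym_d$ consist of the matrices
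$$
t\begin{pmatrix}1&u^\tp\\u&uu^\tp+E\end{pmatrix},\qquad A^{-1}\le|t|\le A,\quad u\in A\tau,\quad\|E\|\le A\nu^2.
$$
If $\tau\subset\tau'$, then $\Gamma_A(\tau)\subset\Gamma_A(\tau')$.

\begin{lem}[Conical form]\label{lem:cone}
The conclusion of Theorem~\ref{thm:PV} holds for Schwartz functions $F_\tau$ on $\Sym_d$ with $\supp\widehat{F_\tau}\subset\Gamma_A(\tau)$.
\end{lem}

\begin{proof}
Let $\nu_0$ be a small dyadic constant. Split the range of $t$ by a smooth partition of unity and dilate. At the cost of a constant depending on $\nu_0$, we may assume that $1\le t\le1+\nu_0^2$ on all the supports.

Suppose first that $\nu=\nu_0$. The blocks $v=tu$ and $M=t(uu^\tp+E)$ then satisfy $v\in A'\tau$ and $\|M-vv^\tp\|\le A'\nu_0^2$, where $A'$ depends only on $A$ and $n$. Fix the variable dual to $t$, apply Theorem~\ref{thm:PV} in the other variables, and integrate. If $\nu_0$ is small enough, this gives the inequality with constant $\nu_0^{-n(1/2-1/p)-2\eps}$.

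Now let $\tau'=u_0+\sigma[0,1]^n$ be any dyadic cube, and let $g\in\GL_d(\R)$ send $(1,u)$ to $(1,(u-u_0)/\sigma)$ for all $u$. The linear map $M\mapsto gMg^\tp$ acts by
$$
(t,u,E)\longmapsto\bigl(t,(u-u_0)/\sigma,E/\sigma^2\bigr).
$$
Hence the same constant serves to split $\tau'$ into cubes of side $\nu_0\sigma$. Iterate until the side lies in $[\nu,\nu/\nu_0)$, and finish with the triangle inequality.
\end{proof}

\begin{prop}[Decoupling into sectors]\label{prop:dec}
Let $\psi$ be annular, let $R\in\R$, and suppose that $T^{-d}\le\Delta\ll(\rho T)^2$. For $\theta\in\Theta_\rho$, let $\mu_\theta$ be a complex measure of total variation $T^{O(1)}$ supported in $\{x\in2\theta:|x|\asymp T\}$, and put
$$
F_\theta(Q)=\int\psi\left(\frac{Q(x)-R}\Delta\right)d\mu_\theta(x).
$$
For $2\le p\le2d+2$ we have, up to a negligible term,
$$
\Bigl\|\sum_\theta F_\theta\Bigr\|_{L^p(\cK)}\lesssim\rho^{-(d-1)(\frac12-\frac1p)}\Bigl(\sum_\theta\|F_\theta\|_{L^p(\cK^*)}^p\Bigr)^{1/p}.
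$$
\end{prop}

\begin{proof}
By symmetry it suffices to treat the sectors over $\{1\}\times[0,1]^n$. Fix $\eps>0$. We may assume that $\rho\le T^{-\eps}$, since otherwise the triangle inequality suffices. Choose $\chi\in C_c^\infty(\cK^*)$ equal to $1$ on $\cK$, and obtain $\chi_T$ from it by smoothly removing the frequencies larger than $T^\eps$. Then $\|(\chi-\chi_T)F_\theta\|_p$ is negligible.

The Fourier transform of $\chi_TF_\theta$ is supported within $O(T^\eps)$ of the matrices $txx^\tp/\Delta$ with $|t|\asymp1$ and $x\in\supp\mu_\theta$. Divide all frequencies by $T^2/\Delta\gg\rho^{-2}$. The support then lies in $\Gamma_A(\tau)$, where $A=O(1)$ and $\tau$ is the dyadic cube of side $\asymp T^\eps\rho$ containing the base of $\theta$. Apply Lemma~\ref{lem:cone} to these cubes. Then split each of them into its $T^{O(\eps)}$ sectors by the triangle inequality.
\end{proof}

\section{Mean values over lattices}

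We record three estimates for averages over $Q$. Let $Q_0$ be the diagonal form with entries $\pm1$ having the same signature as the forms in $\cK^*$. The map $g\mapsto Q_0\circ g$ is a submersion, so there is a compact set $\Omega\subset\GL_d(\R)$ such that
\begin{equation}\label{eq:transfer}
\int_{\cK^*}F(Q)\,dQ\ll\int_\Omega F(Q_0\circ g)\,dg
\end{equation}
for every $F\ge0$ supported in $\cK^*$.

If $X$ is an integral $d\times j$ matrix of rank $j$, put
$$
L(X)=\{y\in\R^j:Xy\in\Z^d\}.
$$
This is a lattice containing $\Z^j$. We shall use the standard fact that $O(D^j)$ lattices contain $\Z^j$ with index at most $D$; the associated Dirichlet series is $\zeta(s)\cdots\zeta(s-j+1)$.

\begin{lem}[Unfolding]\label{lem:unfold}
Let $1\le j\le d$, and let $L$ contain $\Z^j$ with index $D$. For every measurable $F\ge0$ on the real $d\times j$ matrices,
$$
\int_\Omega\sum_{X:\,L(X)=L}F(gX)\,dg\ll D^{-d}\int F(Y)\,dY.
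$$
If $j=d$, the last integral may be restricted to $|\det Y|\asymp D$.
\end{lem}

\begin{proof}
Write $L=B\Z^j$, so that $|\det B|=1/D$. Then $L(X)=L$ exactly when $Z=XB$ is primitive, meaning that its columns extend to a basis of $\Z^d$. The substitution $Y\mapsto YB$ has Jacobian $D^{-d}$, so it suffices to treat $L=\Z^j$.

For $j<d$, Siegel's formula \cite{Si,Ro} states that the mean of $\sum_ZF(gZ)$ over $\SL_d(\R)/\SL_d(\Z)$ is a constant multiple of $\int F$. A compact subset of $\SL_d(\R)$ maps to this quotient with bounded multiplicity. Integrating over $\det g$ gives the claim.

For $j=d$, we have $Z\in\GL_d(\Z)$. Each map $g\mapsto gZ$ preserves Lebesgue measure, and the sets $\Omega Z$ have bounded overlap.
\end{proof}

\begin{lem}[Density of Gram matrices]\label{lem:gram}
Let $2\le j\le d$ and $1\le r\le T$. Let $\mathcal D$ be the set of real matrices $Y=(x_1,\dots,x_j)$ with
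$$
|x_1|\ll T,\qquad Q_0(x_1)\gg T^2,\qquad|x_k-x_1|\ll r\quad(2\le k\le j).
$$
The image of Lebesgue measure on $\mathcal D$ under $Y\mapsto G=Y^\tp Q_0Y$ has density
$$
\ll\mathcal L(G)\,(Tr^{j-1})^{d-j-1}\quad(j<d),\qquad\ll\mathcal L(G)\,|\det G|^{-1/2}\quad(j=d).
$$
Here $\mathcal L=1$ if $Q_0$ is definite, and $\mathcal L(G)=\log(2+T^6/|\det G|)$ otherwise.
\end{lem}

\begin{proof}
The entry $G_{11}=Q_0(x_1)$ has density $O(T^{d-2})$. Fix $x_1$, and write $x_k=(G_{1k}/G_{11})x_1+u_k$ with $Q_0(x_1,u_k)=0$. Then $|u_k|\ll r$ and $dx_k\asymp T^{-1}dG_{1k}\,du_k$. The remaining entries of $G$ are translates of the entries of the Gram matrix $G'$ of $u_2,\dots,u_j$, and $\det G=G_{11}\det G'$. So the required density is $O(T^{d-j-1})$ times that of $G'$.

After a change of basis with bounded distortion, the restriction of $Q_0$ to the orthogonal complement of $x_1$ is plus or minus a sum of squares, or else $d=3$ and it is the split form $(s,s')\mapsto ss'$. In the first case, Wishart's formula gives the density $c|\det G'|^{(d-j-1)/2}$ for $G'$. Since $|\det G'|\ll r^{2(j-1)}$, the lemma follows.

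In the split case with $j=2$, the product $ss'$ has density $O(\log(2+r^2/|G'|))$. For $j=3$, let $U=(u_2,u_3)$, with rows $\mathbf s$ and $\mathbf s'$. Comparing invariant measures gives $dU=c|\det G'|^{-1/2}dG'\,dk$, where $dk$ is Haar measure on $\mathrm O(1,1)$. Up to finite index this group acts by $(\mathbf s,\mathbf s')\mapsto(e^t\mathbf s,e^{-t}\mathbf s')$, and $|\mathbf s||\mathbf s'|\ge|\det U|\asymp|\det G'|^{1/2}$. The values of $t$ that keep both rows $O(r)$ therefore fill an interval of length $O(\log(2+r^4/|\det G'|))$. In both cases the logarithm is $O(\mathcal L(G))$.
\end{proof}

For a unit vector $\nu$, consider the cylinder
$$
B_\nu(h,r)=\{z\in\R^d:|z\cdot\nu|\le h,\ |z-(z\cdot\nu)\nu|\le r\}.
$$

\begin{lem}[Lattice points in cylinders]\label{lem:cyl}
Let $0<h,r\le T^{O(1)}$.
\begin{enumerate}
\item[(i)] We have $\int_{S^{d-1}}\#(\Z^d\cap B_\nu(h,r))^d\,d\nu\lesssim(1+hr^{d-1})^d$.
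\item[(ii)] If $r\le h$, then $B_\nu(h,r)$ contains $O(1+hr+hr^{d-1})$ primitive vectors.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\Omega_1\subset\SL_d(\R)$ be a compact set of positive measure, invariant under $\SO(d)$ on the right. For $g\in\Omega_1$, let $\nu(g)$ be the direction of $g^\tp e_1$ if $h\le r$, and the direction of $g^{-1}e_1$ if $h>r$. In both cases $\nu(g)$ is uniformly distributed, and $gB_{\nu(g)}(h,r)\subset B_{e_1}(Ch,Cr)$. Thus, for $s>0$,
$$
\int_{S^{d-1}}\#(\Z^d\cap B_\nu(h,r))^s\,d\nu\ll\int_{\SL_d(\R)/\SL_d(\Z)}\#(g\Z^d\cap B_{e_1}(Ch,Cr))^s\,dg.
$$
By invariance of $dg$, we may replace the last cylinder by a ball of volume $O(v)$, where $v=1+hr^{d-1}$. The Lipschitz principle bounds the count in this ball by $O(v\,\alpha(g\Z^d))$, where $\alpha$ is the maximum of $1$ and the reciprocal covolumes of the sublattices of all ranks. Moreover, $\alpha\in L^s$ for $s<d$; for both facts see \cite[Section~3]{EMM98}. Take $s=d-\eps$, and use the trivial bound $\#(\Z^d\cap B_\nu(h,r))\le T^{O(1)}$ for the remaining power.

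(ii) Let the integer points of the cylinder span a space of dimension $j$. If $j\le1$, at most two of them are primitive. If $j\ge2$, the section of the cylinder by this space has volume $O(hr^{j-1})$, and the integer points of the space form a lattice of covolume at least $1$. A symmetric convex body whose lattice points span the space contains $O(\text{volume}/\text{covolume})$ of them.
\end{proof}

\section{Clusters of lattice points in a thin shell}\label{sec:clusters}

In this section $d\ge3$, $R\asymp T^2$, and
\begin{equation}\label{eq:range}
T^{2-d}\le\delta\le T^{(3-d)/2},\qquad V=T^{d-2}\delta.
\end{equation}
Choose a dyadic $\rho\le1$ with $\rho^{1-d}\asymp V$, and put $r=\rho T$ and $m=r^{d+1}/T$. Then
\begin{equation}\label{eq:relations}
r\gg T^{1/2},\qquad\delta\asymp Tr^{1-d},\qquad\delta/r^2\asymp1/m.
\end{equation}
For $\theta\in\Theta_\rho$, let $N_\theta(Q,R)$ be the cardinality of
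$$
Y_\theta(Q,R)=\{x\in\Z^d\cap\Sigma\cap\theta:|Q(x)-R|\le\delta\}.
$$
By \eqref{eq:radial}, this set has diameter $O(r)$. Its expected size is $O(1)$, and we show that nearly the same is true in $L^{2d-1}$.

\begin{prop}[Cluster estimate]\label{prop:cluster}
We have
$$
\sum_{\theta\in\Theta_\rho}\int_{\cK^*}N_\theta(Q,R)^{2d-1}\,dQ\lesssim V.
$$
\end{prop}

\subsection{Sets in general position}

\begin{defn}
Let $0<\kappa<1$. A nonempty finite set $Y\subset\Z^d\smallsetminus\{0\}$ is \emph{$\kappa$-broad} if, for every nonzero linear functional $\ell$ on its span, at most $\#Y/4$ points $x\in Y$ satisfy $|\ell(x)|\le\kappa\max_Y|\ell|$.

A tuple $\mathbf y=(y_1,\dots,y_{j-1})$ of points of $[-\kappa^{-j},\kappa^{-j}]^j$ is \emph{$\kappa$-free} if there are $P_1,\dots,P_{j-1}\in\Sym_j$, with zero diagonal and entries in $[-1,1]$, such that
$$
P_i(y_k)=0\quad(k<i),\qquad|P_i(y_i)|\ge\kappa^2.
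$$
\end{defn}

The \emph{rank} of a set is the dimension of its linear span.

\begin{lem}[Broad subsets]\label{lem:broad}
For every $\eps>0$ there is $\kappa>0$ such that each nonempty set $Y_0$ of nonzero integer vectors of length $O(T)$ has a $\kappa$-broad subset $Y$ with $\#Y\gg T^{-\eps}\#Y_0$.
\end{lem}

\begin{proof}
Start with $Y=Y_0$. If $Y$ is not $\kappa$-broad, choose an offending $\ell$ and replace $Y$ by
$$
Y'=\{x\in Y:|\ell(x)|\le\kappa\max\nolimits_Y|\ell|\},\qquad\#Y'>\#Y/4.
$$
We bound the number of such steps. For $Y$ of rank $j$, let $v(Y)$ be the maximum of $|b_1\wedge\dots\wedge b_j|$ over $b_i\in Y$. Then $1\le v(Y)\ll T^d$.

In a basis attaining this maximum, all points of $Y$ have coordinates in $[-1,1]$. Hence $\max_Y|\ell|\le j|\ell(b_k)|$ for some $k$. Replacing the $k$th coordinate by $\ell/\ell(b_k)$ is a change of coordinates of determinant one, and the new coordinate is at most $j\kappa$ in absolute value on $Y'$. So either $Y'$ has smaller rank, or $v(Y')\le d\cdot d!\,\kappa\,v(Y)$. For small $\kappa$, the process therefore stops after $O(1+\log T/\log(1/\kappa))$ steps. Each step loses at most a factor $4$, which proves the lemma.
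\end{proof}

\begin{lem}[Many free tuples]\label{lem:tuples}
Let $Y$ be $\kappa$-broad of rank $j\ge2$. There are at least $(\#Y/2)^{2j-1}$ pairs $(X,\mathbf y)$ in which $X=(x_1,\dots,x_j)$ has rank $j$, the tuple $\mathbf y$ is $\kappa$-free, and all the points $x_k$ and $Xy_i$ belong to $Y$.
\end{lem}

\begin{proof}
Let $b_1,\dots,b_j\in Y$ attain $v(Y)$, and compute determinants in this basis. We choose $x_1,\dots,x_j\in Y$ in turn so that
$$
|\det(x_1,\dots,x_k,b_{k+1},\dots,b_j)|\ge\kappa^k.
$$
As a function of $x_k$, this determinant is a linear functional whose absolute value at $b_k$ is at least $\kappa^{k-1}$. So there are at least $3\#Y/4$ choices at each step. By Cramer's rule, every point of $Y$ is then $Xy$ with $y\in[-\kappa^{-j},\kappa^{-j}]^j$.

Suppose that $y_1,\dots,y_{i-1}$ have been chosen, with $i\le j-1$. The list $x_1,\dots,x_j,Xy_1,\dots,Xy_{i-1}$ has at most $2j-2$ members. Split it into two groups of at most $j-1$ members. Choose nonzero functionals $\ell_1,\ell_2$ on the span of $Y$, each vanishing on one group and normalized by $\max_Y|\ell_1|=\max_Y|\ell_2|=1$. At least half of the points of $Y$ satisfy both $|\ell_1|>\kappa$ and $|\ell_2|>\kappa$. Take any of them as $Xy_i$, and put $P_i(y)=\ell_1(Xy)\ell_2(Xy)$.
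\end{proof}

\subsection{Proof of Proposition~\ref{prop:cluster}}
Fix $\eps>0$ and the corresponding $\kappa$; constants may now depend on them.

\smallskip
\noindent\textbf{Step 1: reduction to tuples.}
Whenever $Y_\theta(Q,R)$ is nonempty, let $Y$ be the subset given by Lemma~\ref{lem:broad}, and let $j$ be its rank. By \eqref{eq:radial} and $\delta\le1$, the directions of distinct points of $Y$ are $\gg1/T$ apart. They lie in a cap of radius $O(\rho)$ on a sphere of dimension $j-1$, so
$$
\#Y\ll r^{j-1}.
$$
If $j=1$, this gives $N_\theta\ll T^\eps$. Each $x$ with $|x|\asymp T$ satisfies $|Q(x)-R|\le\delta$ on a set of forms of measure $O(\delta/T^2)$, so $\sum_\theta\int N_\theta\,dQ\ll V$. The case $j=1$ thus contributes $T^{O(\eps)}V$.

Let $j\ge2$. For a pair $(X,\mathbf y)$ from Lemma~\ref{lem:tuples}, put $D(X)=[L(X):\Z^j]$. The proof of that lemma identifies $Y$ with a bounded subset of $L(X)$, so $\#Y\ll D(X)$. Combining the two bounds for $\#Y$, we get
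$$
(\#Y)^{2d-1}\ll\sum_{(X,\mathbf y)}(\#Y)^{2(d-j)}\ll\sum_{(X,\mathbf y)}\bigl(D(X)r^{j-1}\bigr)^{d-j}.
$$
It is therefore enough to prove, for $2\le j\le d$, that
\begin{equation}\label{eq:Tj}
\mathcal T_j:=\int_{\cK^*}\sum_{(X,\mathbf y)}\bigl(D(X)r^{j-1}\bigr)^{d-j}\,dQ\lesssim V.
\end{equation}
Here the sum runs over all $X$ of rank $j$ and all $\kappa$-free $\mathbf y$ for which the $2j-1$ points $x_k$, $Xy_i$ lie in a single set $Y_\theta(Q,R)$.

\smallskip
\noindent\textbf{Step 2: the possible relations.}
We sort the terms of \eqref{eq:Tj} according to $L=L(X)$ and $\mathbf y$, considering only those $L$ that occur. Their index $D$ is at most $|x_1\wedge\dots\wedge x_j|\ll T^d$.

Any two points $x,x'$ of $Y_\theta(Q,R)$ satisfy
\begin{equation}\label{eq:inner}
Q(x,x')=\tfrac12\bigl(Q(x)+Q(x')-Q(x-x')\bigr)=R+O(r^2).
\end{equation}
Let $\sigma(y)$ be the sum of the coordinates of $y\in\R^j$. By \eqref{eq:inner}, $Q(x_1,Xy_i)$ equals both $R+O(r^2)$ and $\sigma(y_i)R+O(r^2)$. So each $y_i$ belongs to
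$$
\mathcal Y(L)=\{y\in L:|y|\le C,\ |\sigma(y)-1|\le C\rho^2\}.
$$
Take one $X$ that occurs with $L(X)=L$. For $y\in\mathcal Y(L)$, the vector $Xy$ is $\sigma(y)x_1$ plus a bounded combination of the vectors $x_k-x_1$. Inside the $j$-dimensional span of $X$, it thus lies within $O(r^2/T)$ of a fixed $(j-1)$-dimensional disc of radius $O(r)$. These vectors are integral, and $1\ll r^2/T\le r$. Hence
\begin{equation}\label{eq:YL}
\#\mathcal Y(L)\ll r^{j+1}/T=m\,r^{j-d}.
\end{equation}

\smallskip
\noindent\textbf{Step 3: the weight of one relation.}
Fix $L$ and $\mathbf y$, and let $\mathcal W(L,\mathbf y)$ be the integral over $\cK^*$ of the number of corresponding $X$. The Gram matrix $G=X^\tp QX$ lies in the set $\mathcal G\subset\Sym_j$ defined by
$$
|G_{kk}-R|\le\delta,\qquad G_{kl}=R+O(r^2),\qquad|G(y_i)-R|\le\delta\quad(1\le i\le j-1).
$$
Consider the linear map $P\mapsto(P(y_i))_{i}$ from forms with zero diagonal to $\R^{j-1}$. The matrix $(P_i(y_k))$ is triangular, with bounded entries and with diagonal entries at least $\kappa^2$ in absolute value. So the map has a right inverse of bounded norm. Fixing the diagonal of $G$ first, we obtain
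$$
\vol\mathcal G\ll\delta^{j}\cdot\delta^{j-1}(r^2)^{\binom j2-(j-1)}=\delta^{2j-1}r^{(j-1)(j-2)}.
$$
By \eqref{eq:relations},
$$
\delta^{2j-1}r^{(j-1)(j-2)}(Tr^{j-1})^{d-j-1}=V\left(\frac{\delta r^{d-1}}T\right)^{j-1}\left(\frac\delta{r^2}\right)^{j-1}\asymp Vm^{1-j}.
$$
If $Q=Q_0\circ g$ with $g\in\Omega$, then $gX$ lies in the set $\mathcal D$ of Lemma~\ref{lem:gram} and has Gram matrix $G$ with respect to $Q_0$. Therefore \eqref{eq:transfer} and Lemmas~\ref{lem:unfold} and~\ref{lem:gram} give
\begin{equation}\label{eq:W}
\mathcal W(L,\mathbf y)\lesssim
\begin{cases}
D^{-d}\,Vm^{1-j},&j<d,\\
D^{-d-1}\,Tr^{d-1}\,Vm^{1-d},&j=d.
\end{cases}
\end{equation}
In the indefinite ternary case, the factor $\mathcal L(G)$ costs only $O(\log T)$. Indeed, for $j=3$ we have $|\det G|\asymp D^2\ge1$. For $j=2$, once the diagonal is fixed, $G_{12}$ lies in an interval of length $O(\delta)$, over which $\mathcal L(G)$ has integral $O(\delta\log T)$.

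\smallskip
\noindent\textbf{Step 4: the case $j<d$.}
By \eqref{eq:YL} and \eqref{eq:W},
$$
\mathcal T_j\lesssim\sum_L(Dr^{j-1})^{d-j}\,(mr^{j-d})^{j-1}\,D^{-d}Vm^{1-j}=V\sum_LD^{-j}\lesssim V.
$$

\smallskip
\noindent\textbf{Step 5: the case $j=d$.}
Here we need a second bound for $\#\mathcal Y(L)$. Write $\sigma(L)=h^{-1}\Z$ with $h$ a positive integer. Let $L_0=L\cap\ker\sigma$, and let $D_0$ be the index of $\Z^d\cap\ker\sigma$ in $L_0$. Then $D=hD_0$. The set $\mathcal Y(L)$ meets $O(1+h\rho^2)$ level sets of $\sigma$, and has $O(D_0)$ points in each. Together with \eqref{eq:YL}, this gives
$$
\#\mathcal Y(L)\ll m\lambda,\qquad\lambda:=\min\{1,\,D_0(1+h\rho^2)/m\}.
$$
Given $L_0$ and $h$, we have $L=L_0+\Z v$ with $v\in(e_1+L_0)/h$, which leaves $h^{d-1}$ possibilities. Thus $O(D_0^{d-1}h^d)$ lattices have $h$ and $D_0$ in prescribed dyadic ranges. By \eqref{eq:W}, their contribution to $\mathcal T_d$ is
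$$
\lesssim V\,\frac{Tr^{d-1}}{hD_0^2}\,\lambda^{d-1}.
$$
If $h\rho^2\ge1$, we use $\lambda^{d-1}\le\lambda\ll D_0h\rho^2/m$. Since $Tr^{d-1}\rho^2=m$, the contribution is $\lesssim V$. If $h\rho^2<1$, we use $\lambda^{d-1}\le\lambda^2\ll D_0^2/m^2$. The contribution is then $\lesssim VT^3/r^{d+3}\ll V$, because $r\gg T^{1/2}$ and $d\ge3$. There are $O(\log^2T)$ dyadic ranges, so \eqref{eq:Tj} follows. \qed

\section{Moment bounds for thin shells}

We now combine decoupling with the cluster estimate. Since Proposition~\ref{prop:dec} applies to annular functions, we first decompose the window.

\subsection{Frequency decomposition}
Let $w\in C_c^\infty(\R^d\smallsetminus\{0\})$ and let $\psi$ be annular. For $T^{-d}\le\Delta\le T^{3/2}$, put $K=T/\Delta$ and
\begin{align*}
S_\Delta(Q,R)&=\sum_{x\in\Z^d}w(x/T)\,\psi\left(\frac{Q(x)-R}\Delta\right),\\
I(\xi)&=\int_{\R^d}w(x/T)\,\psi\left(\frac{Q(x)-R}\Delta\right)e(-\xi\cdot x)\,dx.
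\end{align*}
Poisson summation gives $S_\Delta=\sum_{\xi\in\Z^d}I(\xi)$.

\begin{lem}\label{lem:poisson}
There is $C_0\ge1$ such that, uniformly for $Q\in\cK^*$ and $R\in\R$, the sum of $|I(\xi)|$ over the $\xi\in\Z^d$ outside $K/C_0\le|\xi|\le C_0K$ is negligible. In particular, $I(0)$ is negligible, and $S_\Delta$ is negligible when $\Delta>C_0T$.
\end{lem}

\begin{proof}
Write $\psi$ as the inverse Fourier transform of $\widehat\psi$, and put $x=Ty$. The phase in $y$ is $T(tKQ(y)-\xi\cdot y)$ with $|t|\asymp1$, and $|Qy|\asymp1$ on $\supp w$. For the stated $\xi$, its gradient is $\gg T(K+|\xi|)\ge T^{1/2}$, while its second derivatives are $O(TK)$. Now integrate by parts repeatedly.
\end{proof}

Let $\widehat\phi\in C_c^\infty([-1,1])$ and $T^{-d}\le\delta\le T$. Fix $\beta\in C_c^\infty([-2,2])$ equal to $1$ on $[-1,1]$. Let $\Delta$ run over the numbers $2^k\delta\le T^{3/2}$ with $k\ge0$, and let $\Delta_*$ be twice the largest of them. Telescoping gives
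\begin{equation}\label{eq:LP}
\phi(s/\delta)=\sum_\Delta\frac\delta\Delta\,\psi_\Delta(s/\Delta)+\frac\delta{\Delta_*}\,\phi_*(s/\Delta_*),
\end{equation}
where
$$
\widehat{\psi_\Delta}(t)=\widehat\phi(\delta t/\Delta)\bigl(\beta(t)-\beta(2t)\bigr),\qquad\widehat{\phi_*}(t)=\widehat\phi(\delta t/\Delta_*)\beta(t).
$$
The $\psi_\Delta$ are annular, with uniform bounds.

\subsection{The moment bound}

\begin{theorem}\label{thm:moment}
Let $d\ge3$, let $\delta$ and $V$ be as in \eqref{eq:range}, and suppose that $\supp w\subset\Sigma$. Put
$$
F(Q,R)=\sum_{x\in\Z^d}w(x/T)\,\phi\left(\frac{Q(x)-R}\delta\right)-\int_{\R^d}w(x/T)\,\phi\left(\frac{Q(x)-R}\delta\right)dx.
$$
Then, with $p=2d-1$ and uniformly in $R$,
\begin{equation}\label{eq:moment}
\|F(\cdot,R)\|_{L^p(\cK)}\lesssim V^{1/2}.
\end{equation}
Consequently,
\begin{equation}\label{eq:maximal}
\int_\cK\sup_{R\in J_T}\left|\frac{F(Q,R)}V\right|^{p}dQ\lesssim T^dV^{-(2d+1)/2}.
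\end{equation}
\end{theorem}

\begin{proof}
Insert \eqref{eq:LP} into the definition of $F$. The derivatives of order $k$ of $x\mapsto w(x/T)\phi_*((Q(x)-R)/\Delta_*)$ are $O_k(T^{-k/2})$, since $\Delta_*\asymp T^{3/2}$. By Poisson summation, its sum and its integral differ negligibly. By Lemma~\ref{lem:poisson}, it remains to bound $(\delta/\Delta)S_\Delta$, with $\psi=\psi_\Delta$, for the $O(\log T)$ values $\Delta\le C_0T$.

Take $\rho$ as in Section~\ref{sec:clusters}. Then $\Delta\ll T\ll(\rho T)^2$ by \eqref{eq:relations}. Let $F_\theta$ be the part of $S_\Delta$ coming from $x\in\theta$. We have
$$
\frac\delta\Delta|F_\theta(Q)|\ll\sum_k\frac\delta\Delta\left(1+\frac{|k|\delta}\Delta\right)^{-2}N_\theta(Q,R+k\delta),
$$
where only integers $k$ with $R+k\delta\asymp T^2$ are needed, since $Q(x)\asymp T^2$ when $w(x/T)\ne0$. The coefficients have bounded sum. Minkowski's inequality and Proposition~\ref{prop:cluster} therefore give
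$$
\frac\delta\Delta\Bigl(\sum_\theta\|F_\theta\|_{L^p(\cK^*)}^p\Bigr)^{1/p}\lesssim V^{1/p}.
$$
As $\rho^{1-d}\asymp V$, Proposition~\ref{prop:dec} proves \eqref{eq:moment}.

Finally, apply \eqref{eq:sobolev} at scale $\delta$, and use \eqref{eq:moment} for both $\phi$ and $\phi'$. The left side of \eqref{eq:maximal} is $\lesssim(T^2/\delta)V^{-p/2}=T^dV^{-1-p/2}$.
\end{proof}

\section{Maximal bounds for thick shells}

In this section $d\ge2$, the forms in $\cK^*$ are positive definite, and $\Sigma=\R^d$. We bound the pieces $S_\Delta$ that make up the lattice-point remainder.

\begin{prop}\label{prop:thick}
Let $p=\max\{2d,6\}$. For $T^{\vartheta_d+2-d}\le\Delta\le T^{3/2}$,
$$
\Bigl\|\sup_{R\in J_T}|S_\Delta(\cdot,R)|\Bigr\|_{L^p(\cK)}\lesssim T^{\vartheta_d}.
$$
\end{prop}

\begin{proof}
By Lemma~\ref{lem:poisson}, we may assume that $K=T/\Delta\ge1/C_0$. The derivative of an annular function is annular. So, by \eqref{eq:sobolev}, a bound for $\|S_\Delta(\cdot,R)\|_{L^p(\cK)}$ that is uniform in $R\in J_T$ gives a bound for the supremum at the cost of a factor $(TK)^{1/p}$. Fix a small $\eps>0$.

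\smallskip
\noindent\textbf{Case 1: $d\ge3$ and $\Delta\le T^{2/(d+1)}$.}
Put $r=\max\{1,\Delta^{1/2}\}$ and take $\rho\asymp r/T$. Let $F_\theta$ be the part of $S_\Delta$ coming from $x\in\theta$. Up to a negligible term, $|F_\theta|\ll M_\theta$, where $M_\theta$ counts the $x\in\Z^d\cap\theta$ with $|Q(x)-R|\le T^\eps\Delta$.

If $x$ and $x+z$ are both counted, then $|z|\ll r$ by \eqref{eq:radial}, and
$$
2Q(x,z)=Q(x+z)-Q(x)-Q(z)\ll T^\eps r^2.
$$
Hence $M_\theta\le n(Qx/|Qx|)$, where
$$
n(\nu)=\#\bigl(\Z^d\cap B_\nu(CT^{\eps-1}r^2,Cr)\bigr).
$$
This cylinder has height $O(1)$ and volume $O(T^\eps)$. So $n(\nu)\ll r^{d-1}$, and Lemma~\ref{lem:cyl}(i) gives
$$
\int_{S^{d-1}}n(\nu)^{2d-1}\,d\nu\ll T^{O(\eps)}r^{(d-1)^2}.
$$
For fixed $x$, the vector $Qx/|x|=s\nu$ has bounded density as $Q$ ranges over $\cK^*$, with $s\asymp1$ and $\nu\cdot x\asymp T$. For each $\nu$, the condition $|Q(x)-R|\le T^\eps\Delta$ confines $s$ to an interval of length $O(T^{\eps-2}\Delta)$. Summing over the $O(T^d)$ possible $x$, we obtain
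$$
\sum_\theta\int_{\cK^*}M_\theta^{2d}\,dQ\ll T^{O(\eps)}T^{d-2}\Delta\,r^{(d-1)^2}.
$$
The $2d$th power of the factor in Proposition~\ref{prop:dec} is $(T/r)^{(d-1)^2}$. Therefore $\|S_\Delta\|_{2d}^{2d}\lesssim T^{(d-1)^2+d-2}\Delta$. Multiplying by $TK=T^2/\Delta$ gives $T^{d^2-d+1}=T^{2d\vartheta_d}$, as required.

\smallskip
In the other two cases we use the dual sum. Up to a negligible term, $S_\Delta=\sum_{\ell\le C_0K}S^{(\ell)}$, where $S^{(\ell)}$ is the sum of $I(\xi)$ over the $\xi$ with $K/C_0\le|\xi|\le C_0K$ whose coordinates have greatest common divisor $\ell$. Fix $\ell$, and put $H=C_0K/\ell$.

Let $\rho\gg(TK)^{-1/2}$ be dyadic, so that $\Delta\ll(\rho T)^2$. Choose a partition of unity $\{\chi_\theta\}$, homogeneous of degree zero, with $\chi_\theta$ supported in $2\theta$ and having $k$th derivatives $O(\rho^{-k})$ on the unit sphere. Inserting $\chi_\theta(x)$ into $I(\xi)$ defines $I_\theta(\xi)$. This gives a decomposition $S^{(\ell)}=\sum_\theta F_\theta$ to which Proposition~\ref{prop:dec} applies.

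In $I_\theta(\xi)$, put $x=sQ^{-1/2}\omega$ with $\omega\in S^{d-1}$. The integral in $s$ contributes $O(T^{d-2}\Delta)$. The integral in $\omega$ has a linear phase of size $\asymp TK\gg\rho^{-2}$, and an amplitude adapted to a cap of radius $O(\rho)$. Rescale this cap to unit size. Stationary phase then bounds the integral by $O((TK)^{-(d-1)/2})$. Integration by parts shows that it is negligible unless $\pm\xi$ makes an angle $O(T^\eps\rho)$ with $Qx_\theta$, where $x_\theta$ is a unit vector in $\theta$. Thus, up to a negligible term,
\begin{equation}\label{eq:dual}
|F_\theta(Q)|\ll T^{(d-1)/2}K^{-(d+1)/2}\,n^*(Qx_\theta/|Qx_\theta|),
\end{equation}
where $n^*(\nu)$ counts the primitive vectors in $B_\nu(H,H\min\{1,CT^\eps\rho\})$. The direction of $Qx_\theta$ has bounded density, so Proposition~\ref{prop:dec} gives
\begin{equation}\label{eq:dualdec}
\|S^{(\ell)}\|_{L^p(\cK)}\lesssim T^{(d-1)/2}K^{-(d+1)/2}\rho^{-(d-1)/2}\bigl(1+\|n^*\|_{L^p(S^{d-1})}\bigr).
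\end{equation}

\smallskip
\noindent\textbf{Case 2: $d\ge3$ and $\Delta>T^{2/(d+1)}$.}
Take $\rho\asymp H^{-d/(d-1)}$. This is allowed because $K<T^{(d-1)/(d+1)}$. The cylinder has volume $T^{O(\eps)}$, so Lemma~\ref{lem:cyl} gives
$$
\int(n^*)^d\,d\nu\ll T^{O(\eps)},\qquad\sup n^*\ll T^{O(\eps)}H^{(d-2)/(d-1)}.
$$
Hence $\|n^*\|_{2d}\ll T^{O(\eps)}H^{(d-2)/(2d-2)}$. Since $\rho^{-(d-1)/2}\asymp H^{d/2}$, summing \eqref{eq:dualdec} over $\ell$ yields
$$
\|S_\Delta\|_{2d}\lesssim T^{(d-1)/2}K^{-1/(2d-2)}.
$$
After multiplication by $(TK)^{1/(2d)}$, this is $\lesssim T^{\vartheta_d}$.

\smallskip
\noindent\textbf{Case 3: $d=2$.}
Here $K\le T^{2/5}$. With $\rho=1$, the bound \eqref{eq:dual} gives $|S_\Delta|\ll(TK)^{1/2}$ pointwise, which suffices if $K\le T^{1/5}$. Otherwise take $\rho\asymp\max\{H^{-2},(TK)^{-1/2}\}$. Lemma~\ref{lem:cyl}(ii) gives $1+n^*\ll T^\eps H^2\rho$, so \eqref{eq:dualdec} yields
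$$
\|S_\Delta\|_6\lesssim T^{1/2}K^{-3/2}\bigl(K+K^2(TK)^{-1/4}\bigr).
$$
After multiplication by $(TK)^{1/6}$, this becomes $T^{2/3}K^{-1/3}+(TK)^{5/12}$. For $T^{1/5}\le K\le T^{2/5}$, it is $O(T^{3/5})$.
\end{proof}

\section{Counting and completion}

It remains to remove the smoothing. From now on $T$ runs through the powers of $2$. We fix $\phi\ge0$ with $\int\phi=1$ and $\widehat\phi\in C_c^\infty([-1,1])$. Each set of forms under consideration is covered by countably many balls $\cK$ as in Section~2, so we may work in one of them.

\subsection{Short windows}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\Sigma$ be the cone over $\supp f$. Take $w(x)=\chi(|x|)f(x/|x|)$, where $0\le\chi\in C_c^\infty((0,\infty))$ and $\chi(|x|)=1$ whenever $x\in\Sigma$ and $\frac12\le Q(x)\le9$ for some $Q\in\cK$.

It suffices to treat each rational $\eps\in(0,1/(2d+1))$. Put $\delta=T^{-2\gamma_d+\eps}$. Then \eqref{eq:range} holds, and $V=T^{2d/(2d+1)+\eps}$. The right side of \eqref{eq:maximal} is a negative power of $T$, so the sum over dyadic $T$ converges. Hence, for almost every $Q\in\cK$,
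\begin{equation}\label{eq:ae}
\sup_{R\in J_T}|F(Q,R)|=o(V).
\end{equation}

Fix such a $Q$, and let $b-a\ge a^{-\gamma_d+\eps}$. We prove the asymptotic formula for any choice of endpoint conventions, so by subdivision we may assume that $b\le2a$. Choose $T$ with $T^2\le a<4T^2$. Then $b-a\gg T^\eps\delta$. Put $\delta'=T^{\eps/2}\delta$ and
$$
h^\pm(s)=\frac1\delta\int_{a\mp\delta'}^{b\pm\delta'}\phi\left(\frac{s-R}\delta\right)dR.
$$
Up to negligible errors, $h^-\le\mathbf 1_{(a,b)}\le\mathbf 1_{[a,b]}\le h^+$. Integrating \eqref{eq:ae} over $R$ gives
$$
\sum_{x\in\Z^d}w(x/T)h^\pm(Q(x))=\int w(x/T)h^\pm(Q(x))\,dx+o\bigl(T^{d-2}(b-a)\bigr).
$$
The two integrals on the right differ by $O(T^{d-2}\delta')=o(T^{d-2}(b-a))$. The integral in the theorem is a positive constant times $b^{d/2}-a^{d/2}\asymp T^{d-2}(b-a)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:indefinite}]
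For $d=3$, apply Theorem~\ref{thm:general} to $Q$ and to $-Q$. Use a countable family of functions $f$ such that every nonempty open subset of $S^2$ contains the support of one of them. For $d>3$, an indefinite form remains indefinite on some sublattice of $\Z^d$ of rank three. There are countably many such sublattices, and restriction to each is a surjective linear map $\Sym_d\to\Sym_3$. Preimages of null sets under these maps are null, so the ternary case applies.
\end{proof}

\subsection{The lattice-point remainder}

\begin{proof}[Proof of Theorem~\ref{thm:remainder}]
Put $\delta=T^{\vartheta_d+2-d}$ and $\Phi(s)=\int_s^\infty\phi$. Define
$$
E^\sharp(Q,R)=\sum_{x\in\Z^d}\Phi\left(\frac{Q(x)-R}\delta\right)-\int_{\R^d}\Phi\left(\frac{Q(x)-R}\delta\right)dx.
$$
Since $0\le\Phi\le1$ and $\phi$ decays rapidly, for $T^2\le R\le4T^2$ and small $\eps>0$ we have
$$
|E_Q(\sqrt R)|\le\max_\pm|E^\sharp(Q,R\pm T^\eps\delta)|+O(T^{\vartheta_d+\eps}).
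$$
Integrating \eqref{eq:LP} gives
$$
\Phi(s/\delta)=\sum_\Delta\Psi_\Delta(s/\Delta)+\Phi_*(s/\Delta_*),
$$
where $\Psi_\Delta(s)=\int_s^\infty\psi_\Delta$ is annular and $\Phi_*(s)=\int_s^\infty\phi_*$. The derivatives of order $k\ge1$ of $x\mapsto\Phi_*((Q(x)-R)/\Delta_*)$ have $L^1$-norm $O_k(T^{d-k/2})$. So this term contributes negligibly to $E^\sharp$, by Poisson summation.

In the other terms we may insert, with negligible error, a weight $w(x/T)$ with $w$ equal to $1$ on a sufficiently large annulus. Their integrals are negligible by Lemma~\ref{lem:poisson}, and their sums are bounded by Proposition~\ref{prop:thick}. Thus
$$
\Bigl\|\sup_{R\in J_T}|E^\sharp(\cdot,R)|\Bigr\|_{L^p(\cK)}\lesssim T^{\vartheta_d}.
$$
Markov's inequality and the Borel--Cantelli lemma along dyadic $T$ finish the proof.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}
The asymptotic formula is Theorem~\ref{thm:general} with $d=3$ and $f=1$. For the dimension bound, fix $h>0$. Let $\mathcal E_T(h)$ be the set of $Q\in\cK$ which, for some $R\in J_T$, take no value in $(R-h,R+h)$ on $\Z^3$.

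Take $\delta=T^{-\eps}$, and take $w$ as in the proof of Theorem~\ref{thm:general} with $f=1$. For such $Q$ and $R$, the sum in $F(Q,R)$ is negligible, while the integral is $\gg V=T^{1-\eps}$. By \eqref{eq:maximal}, the measure of $\mathcal E_T(h)$ is therefore $O(T^{-1/2+4\eps})$.

For a small constant $c=c(h,\cK)>0$, every form in $\cK$ within $cT^{-2}$ of $\mathcal E_T(2h)$ belongs to $\mathcal E_T(h)$. Since $\dim\Sym_3=6$, the set $\mathcal E_T(2h)$ can be covered by $O(T^{23/2+4\eps})$ balls of radius $O(T^{-2})$. The forms lying in $\mathcal E_T(2h)$ for infinitely many dyadic $T$ thus make up a set of Hausdorff dimension at most $23/4$. Every form in $\cK$ whose gaps do not tend to zero lies in this set for some rational $h>0$. This proves Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{BG} V. Bentkus and F. G\"otze, \emph{Lattice point problems and distribution of values of quadratic forms}, Ann. of Math. 150 (1999).

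\bibitem{Bo} J. Bourgain, \emph{A quantitative Oppenheim theorem for generic diagonal quadratic forms}, Israel J. Math. 215 (2016).

\bibitem{BD1} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{BD2} J. Bourgain and C. Demeter, \emph{Mean value estimates for Weyl sums in two dimensions}, J. Lond. Math. Soc. 94 (2016).

\bibitem{BGu} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

\bibitem{BGHM} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. 227 (2022).

\bibitem{DL} H. Davenport and D. J. Lewis, \emph{Gaps between values of positive definite quadratic forms}, Acta Arith. 22 (1972).

\bibitem{Du} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. 92 (1988).

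\bibitem{EMM98} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem{EMM05} A. Eskin, G. Margulis and S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. 161 (2005).

\bibitem{GK} A. Ghosh and D. Kelmer, \emph{A quantitative Oppenheim theorem for generic ternary quadratic forms}, J. Mod. Dyn. 12 (2018).

\bibitem{Gor} A. Gorodnik, \emph{Open problems in dynamics and related fields}, J. Mod. Dyn. 1 (2007).

\bibitem{Go04} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. 157 (2004).

\bibitem{Guo} J. Guo, \emph{On lattice points in large convex bodies}, Acta Arith. 151 (2012).

\bibitem{GZ} S. Guo and R. Zhang, \emph{On integer solutions of Parsell--Vinogradov systems}, Invent. Math. 218 (2019).

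\bibitem{GZK} S. Guo and P. Zorin-Kranich, \emph{Decoupling for moment manifolds associated to Arkhipov--Chubarikov--Karatsuba systems}, Adv. Math. 360 (2020).

\bibitem{Hu} M. N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London Math. Soc. 87 (2003).

\bibitem{Ja} V. Jarn\'ik, \emph{\"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden}, Math. Ann. 100 (1928).

\bibitem{Ke} D. Kelmer, \emph{On the mean square of the remainder for the Euclidean lattice point counting problem}, Israel J. Math. 221 (2017).

\bibitem{KY} D. Kelmer and S. Yu, \emph{Values of random polynomials in shrinking targets}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{Kim} W. Kim, \emph{Moments of Margulis functions and indefinite ternary quadratic forms}, arXiv:2403.16563.

\bibitem{KMW} W. Kim, J. Marklof and M. Welsh, \emph{Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for $3$-tori}, arXiv:2601.03209.

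\bibitem{KO} W. Kim and H. Oh, \emph{Quantitative Oppenheim in signature $(2,2)$ via determinant values}, arXiv:2607.18037.

\bibitem{Ma} G. A. Margulis, \emph{Discrete subgroups and ergodic theory}, in: Number theory, trace formulas and discrete groups (Oslo, 1987), Academic Press, 1989.

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

\bibitem{Ro} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955).

\bibitem{Sa} P. Sarnak, \emph{Values at integers of binary quadratic forms}, in: Harmonic analysis and number theory, CMS Conf. Proc. 21, Amer. Math. Soc., 1997.

\bibitem{Sch} W. M. Schmidt, \emph{A metrical theorem in geometry of numbers}, Trans. Amer. Math. Soc. 95 (1960).

\bibitem{Si} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945).

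\bibitem{VK} J. M. VanderKam, \emph{Correlations of eigenvalues on multi-dimensional flat tori}, Comm. Math. Phys. 210 (2000).

\bibitem{Wo} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000).

\end{thebibliography}
\end{document}
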